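\documentclass[11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\setenumerate{label={\normalfont(\alph*)},itemsep=0em}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem*{mainq}{Main question}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Rm}{Rm}
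\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\textbf{Upper curvature bounds, the Bianchi identity, and uniform limits of Riemannian metrics}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Upper bounds on sectional curvature pass to uniform limits of Riemannian metrics, while upper bounds on scalar curvature do not. We show that every closed, convex, $O(n)$-invariant curvature condition containing no line passes to smooth uniform limits. This covers upper bounds on intermediate Ricci curvature, on bi-Ricci curvature in dimension $n\geq4$, and on proper partial sums of the largest eigenvalues of the curvature operator. The main step is to prove that a nearly Euclidean Ricci flow almost preserves every such condition, whether or not it is invariant under Hamilton's ODE. The reason is a compensation effect due to the second Bianchi identity.
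\end{abstract}

\section{Introduction}

Let $\cR$ be the space of algebraic curvature tensors on $\R^n$, $n\geq2$. By a \textbf{curvature condition} we mean a non-empty, closed, convex, $O(n)$-invariant set $\cC\subset\cR$. A metric $g$ satisfies it, written $\Rm(g)\in\cC$, if its curvature tensor lies in $\cC$ in every orthonormal frame.

\begin{mainq}
For which conditions $\cC$ does the implication
\begin{equation}\label{eq:closed}
g_j\to g\text{ locally uniformly and }\Rm(g_j)\in\cC\quad\implies\quad\Rm(g)\in\cC
\end{equation}
hold for smooth metrics $g_j,g$? In particular, does it hold for the \emph{upper} bounds that lie between $\sec\leq\kappa$ and $\scal\leq\kappa$?
\end{mainq}

When \eqref{eq:closed} holds we call $\cC$ \textbf{$C^0$-closed}. Curvature is a nonlinear expression in two derivatives of the metric, and the convergence in \eqref{eq:closed} controls no derivatives. Positive answers have therefore rested on special features of the condition at hand. For instance, $\sec\geq\kappa$ and $\sec\leq\kappa$ are $C^0$-closed by triangle comparison. \textsc{Gromov} \cite{Gro} discovered that $\scal\geq\kappa$ is $C^0$-closed, and \textsc{Bamler} \cite{Bam} reproved this using the fact that Ricci flow preserves that inequality; see \cite{MY} for recent work on weaker types of convergence. In the opposite direction, \textsc{Lohkamp} \cite{Loh} showed that metrics with $\scal<\kappa$ are $C^0$-dense when $n\geq3$.

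The closest general result is due to \textsc{Lebedeva}--\textsc{Petrunin} \cite{LP}. They prove that every curvature condition which implies a \emph{lower bound on sectional curvature} passes to smooth non-collapsed Gromov--Hausdorff limits. When announcing this statement, \textsc{Petrunin} \cite{Pet} expressed the belief that the sectional bound could be relaxed. \textsc{Fujioka} \cite{Fuj} conjectured an analogue of the convergence theorem of \cite{LP} under an upper sectional bound. Most intermediate conditions, however, leave the sectional curvature unbounded in both directions, so comparison geometry does not apply to them.

For uniform convergence we remove the sectional bound entirely. We call $\cC$ \textbf{line-free} if it contains no affine line.

\begin{bigthm}[Line-free conditions are $C^0$-closed]\label{thm:A}
Let $\cC$ be a line-free curvature condition. Then \eqref{eq:closed} holds on every $n$-manifold.
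\end{bigthm}

The statement is local and needs no completeness. By Lohkamp's theorem, the hypothesis on lines cannot simply be omitted. Our main application concerns upper bounds.

\begin{cor}\label{cor:list}
For every continuous function $\kappa$, each of the following properties passes to smooth, locally uniform limits of smooth metrics:
\begin{enumerate}
\item the intermediate Ricci curvature $\Ric_k$ is at most $\kappa$, where $1\leq k\leq n-2$;
\item the sum of the $k$ largest eigenvalues of the curvature operator is at most $\kappa$, where $1\leq k<\binom n2$;
\item the scalar curvature of every tangent $k$-plane is at most $\kappa$, where $2\leq k\leq n-2$;
\item the $k$-intermediate curvature of \cite{BHJ} is at most $\kappa$, where $2\leq k\leq n-2$; for $k=2$ this is the bi-Ricci curvature;
\item the isotropic curvature is at most $\kappa$, where $n\geq5$;
\item $\Ric\leq\kappa$, where $n=3$.
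\end{enumerate}
\end{cor}

Conditions containing a line are those which ignore at least one of the scalar, trace-free Ricci and Weyl parts of the curvature. They include Ricci bounds in dimension $n\geq4$, and we make no claim about them. On the relation between (f) and Lohkamp's work, see Remark \ref{rem:Loh}.

\medskip

As in \cite{Bam}, we smooth the metrics by the Ricci--DeTurck flow. The difficulty is that the conditions above are in general not preserved by the flow. \textsc{Hamilton}'s maximum principle \cite{Ham}, and the almost preservation theorems of \textsc{Richard} \cite{Ric} and \textsc{Bamler}--\textsc{Cabezas-Rivas}--\textsc{Wilking} \cite{BCW}, rely on invariance under the reaction term of the curvature evolution. Our second result needs no such invariance. It concerns \emph{$\e$-flows}, whose derivatives are at most $\e$ in the scale-invariant sense (Definition \ref{def:flow}).

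\begin{bigthm}[Almost preservation]\label{thm:B}
Let $\cC$ be line-free and let $r,\delta>0$. There is $\e>0$ with the following property. If $g(t)$, $0\leq t\leq T\leq\e$, is an $\e$-flow and $\Rm(g(0))\in\cC$ on the ball $B_r$, then
\[
\dist\big(\Rm(0,t),\cC\big)\leq\delta\,\big(1+|\Rm(0,t)|\big)\qquad\text{for all }t\in[0,T].
\]
\end{bigthm}

An $\e$-flow satisfies $|\Rm|\leq C\e/t$. Thus the reaction term can turn the curvature tensor by an angle of order $\e$ in each dyadic time interval, and there is no bound on the number of such intervals. These turns can only add up if the curvature concentrates near a set of codimension two. At this point the second Bianchi identity acts as the differential constraint does in compensated compactness \cite{Tar}. A tensor of the form $\rho(x)S_0$ which satisfies it can vary in two independent directions only if $S_0$ is the curvature tensor of a surface times $\R^{n-2}$. On exactly these tensors the reaction term is parallel to $S_0$, and so it does not turn them.

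That differential constraints limit the dimension of concentration is a known principle, see \textsc{Arroyo-Rabasa}--\textsc{De Philippis}--\textsc{Hirsch}--\textsc{Rindler} \cite{ADHR}. The idea of following a heat extension through the scales, and separating scales with cancellation from scales with improved decay, appears in the work of \textsc{Stolyarov} \cite{Sto} on $L^1$ estimates. Section \ref{sec:comp} adapts this idea to the nonlinear flow.

\subsection*{Outline}
Section \ref{sec:prelim} lists the results we quote. Section \ref{sec:alg} contains the convex geometry and the algebra. In Section \ref{sec:pinched} we derive weighted estimates for flows that are assumed to stay near the condition, and in Section \ref{sec:comp} we show that such flows stay much closer to it on average. Section \ref{sec:final} makes this improvement pointwise and proves Theorems \ref{thm:A} and \ref{thm:B}.

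\section{Preliminaries}\label{sec:prelim}

Balls $B(x,r)$ and $B_r=B(0,r)$, partial derivatives $\p$ and integrals all refer to the Euclidean structure of $\R^n$. We write $\nabla$ for the Levi-Civita connection of the evolving metric and $I\in\cR$ for the tensor of constant curvature $1$.

\subsection{The Ricci--DeTurck flow}

The Ricci--DeTurck flow on $\R^n$ is the equation $\p_tg=-2\Ric+\mathcal L_Wg$, where $W^k=g^{ij}\Gamma_{ij}^k$. It differs from the Ricci flow by a family of diffeomorphisms. On functions, these turn $\p_t-\Delta$ into
\[
\Box\equiv\p_t-g^{ij}\p_i\p_j .
\]
Along the Ricci flow, in the evolving orthonormal frames of \cite{Ham},
\begin{equation}\label{eq:evol}
(\nabla_t-\Delta)\Rm=Q(\Rm),
\end{equation}
where $Q\colon\cR\to\cR$ is a homogeneous, quadratic, $O(n)$-equivariant map.

\begin{dfn}\label{def:flow}
An \textbf{$\e$-flow} is a smooth Ricci--DeTurck flow on $\R^n\times[0,T]$, with bounded derivatives of every order, such that
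\[
\tfrac12g_{\rm eucl}\leq g\leq2g_{\rm eucl},\qquad t^{i/2}|\p^ig|\leq\e\quad\text{for }i=1,\dots,4 .
\]
\end{dfn}

For $\e\leq1$ such a flow satisfies $t|\Rm|+t|\p_tg|\leq C\e$. The rescaling $g(x_0+\lambda x,\lambda^2t)$ is again an $\e$-flow, and its curvature is multiplied by $\lambda^2$. We use the following result of \textsc{Simon} \cite{Sim} and \textsc{Koch}--\textsc{Lamm} \cite{KL}; see also the summary in \cite{Bam}.

\begin{thm}\label{thm:KL}
There is $\e_n>0$ with the following property. Let $g_0$ be a smooth metric on $\R^n$, Euclidean outside a compact set, with $\|g_0-g_{\rm eucl}\|_\infty\leq\e_n$. Then $g_0$ is the initial value of a smooth Ricci--DeTurck flow on $\R^n\times[0,1]$ with bounded derivatives. It satisfies $\frac12g_{\rm eucl}\leq g\leq2g_{\rm eucl}$ and $|\p^ig|\leq C(n,i)t^{-i/2}$. If the initial values converge uniformly, then the flows converge uniformly on $\R^n\times[0,1]$.
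\end{thm}

\subsection{Parabolic equations}

We use the Harnack inequality of \textsc{Krylov}--\textsc{Safonov} \cite{KS}, see \cite[Ch.~VII]{Lie}, in the following form. Let $f\geq0$ satisfy $|\Box f|\leq t^{-1/2}|\p f|+t^{-1}f$ on $B(y,2N\sqrt{t_0})\times(0,t_0]$, where $N\geq2$. Then
\begin{equation}\label{eq:harnack}
f(x,s)\leq C(n,N)f(y,t_0)\qquad\text{if }|x-y|\leq N\sqrt{t_0}\text{ and }\tfrac1N\leq\tfrac s{t_0}\leq1-\tfrac1N .
\end{equation}
If only $f\geq0$ and $\Box f\geq0$, the weak Harnack inequality gives the same bound for the $L^p$ average of $f$ over this set, for some $p>0$.

We also need \textsc{Widder}'s theorem \cite{Wid,Aro}. A non-negative solution $f$ of the heat equation on $\R^n\times(0,L)$ is the heat extension of a non-negative Radon measure, which is the vague limit of $f(\cdot,t)\,dx$ as $t\to0$. In particular, $f$ is either positive or identically zero. Moreover, a difference of two such solutions that vanishes at one time vanishes at all later times.

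\section{Line-free curvature conditions}\label{sec:alg}

We first check that the conditions listed in the introduction are line-free.

\begin{proof}[Proof of Corollary \ref{cor:list}, assuming Theorem \ref{thm:A}]
Theorem \ref{thm:A} is local, so we may take $\kappa$ constant. Each property then defines a curvature condition. Let $R$ be the direction of a line contained in it.

In (a), the sum $\sum_{i=1}^k\sec_R(e_0,e_i)$ vanishes for all orthonormal $e_0,\dots,e_k$. So each Jacobi operator of $R$ has trace zero on all $k$-planes of a space of dimension $n-1>k$, and $R=0$. In (b), the $k$ largest eigenvalues of $R$ have sum $\leq0$ and the $k$ smallest have sum $\geq0$, so $R=0$. In (f), $R$ has vanishing Ricci tensor, so $R=0$.

The remaining conditions have the form $\langle\,\cdot\,,O\Phi\rangle\leq\kappa$ for all $O\in O(n)$. The scalar, trace-free Ricci and Weyl summands of $\cR$ are irreducible and pairwise inequivalent. It therefore suffices that $\Phi$ has a non-zero component in each of them. Let $I_k$ be the curvature tensor of $S^k\times\R^{n-k}$. For $2\leq k\leq n-2$ it is neither Einstein nor conformally flat. Up to a factor, $\Phi=I_k$ in (c) and $\Phi=I-I_{n-k}$ in (d), and both have positive scalar curvature. For (e), the isotropic curvature of the Kulkarni--Nomizu product of $h$ with the metric is a non-zero multiple of $h_{11}+\dots+h_{44}$. This detects the scalar summand and, as $n\geq5$, the trace-free Ricci summand. Isotropic curvature also detects any non-zero four-dimensional Weyl tensor.
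\end{proof}

\subsection{A compact model}

From now on $\cC$ is line-free and \emph{unbounded}. The bounded case will be reduced to this one.

\begin{lem}\label{lem:ell}
There are $\kappa\in\R$, $\sigma\in\{\pm1\}$ and $a>0$ such that $\kappa I\in\cC$ and the linear function $\ell(S,z)\equiv\sigma\scal S+az$ on $\cR\times\R$ satisfies
\[
1+|S|\leq C\,\ell(S,1)\qquad\text{for all }S\in\cC_0\equiv\cC-\kappa I .
\]
\end{lem}

\begin{proof}
Averaging a point of $\cC$ over $O(n)$ gives $\kappa I\in\cC$. The recession cone of $\cC$ is closed, invariant, non-zero and line-free. Hence some linear function dominates the norm on it. Averaging this function over $O(n)$, we find $\sigma$ and $c>0$ with $\sigma\scal S\geq c|S|$ on the cone. As $|S|\to\infty$ in $\cC_0$, the directions $S/|S|$ accumulate in the cone. So $\sigma\scal S\geq\frac c2|S|-C$ on $\cC_0$, and we take $a$ large.
\end{proof}

Upper bounds correspond to $\sigma=-1$. We define
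\[
\cK\equiv\overline{\big\{(S,1)/\ell(S,1):S\in\cC_0\big\}} .
\]
This is a compact, convex, invariant subset of the hyperplane $\{\ell=1\}$. Since $0\in\cC_0$, it contains the point $o\equiv(0,1/a)$. It also contains $(S,z)/\ell(S,z)$ whenever $S\in\cC_0$ and $z\geq1$.

\subsection{Surface tensors}

We call $S\in\cR$ a \textbf{surface tensor} if it is a multiple of $(\xi\wedge\xi')\otimes(\xi\wedge\xi')$ for some $\xi,\xi'\in\R^n$. Put
\[
\cS\equiv\{(S,0):S\text{ is a surface tensor and }\sigma\scal S=1\},\qquad\beta\equiv\dist(\cdot,\cS).
\]
The next lemma contains the two algebraic facts behind the paper. We regard $S$ as a $\Lambda^2$-valued $2$-form, so that the second Bianchi identity has symbol $\xi\wedge S$.

\begin{lem}\label{lem:surface}
Let $S\in\cR$.
\begin{enumerate}
\item If $\xi\wedge S=\xi'\wedge S=0$ for two independent covectors $\xi,\xi'$, then $S$ is a surface tensor.
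\item If $S$ is a surface tensor, then $Q(S)=(\scal S)\,S$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a), every $2$-form $S(\cdot,\cdot,X,Y)$ is divisible by $\xi$ and by $\xi'$, so it is a multiple of $\xi\wedge\xi'$. The pair symmetry of $S$ gives the claim. For (b), apply \eqref{eq:evol} to the product of $\R^{n-2}$ with a surface of constant curvature. The flow remains such a product, and $\p_t\scal=\scal^2$.
\end{proof}

The set $\cS$ is a single $O(n)$-orbit, so it is either contained in $\cK$ or disjoint from it. Fix $\eta\in(0,1)$, with $10\eta<\dist(\cS,\cK)$ in the second case. Let $F$ be the convolution of $(\dist(\cdot,\cK)-2\eta)_+$ with a radial mollifier of radius $\eta$. Then $F$ is smooth, convex, invariant, non-negative and $1$-Lipschitz. It vanishes on the $\eta$-neighbourhood of $\cK$, and
\[
\dist(\cdot,\cK)-3\eta\leq F\leq\dist(\cdot,\cK).
\]
The set $\cN\equiv\{\ell=1,\ F\leq2\eta\}$ is compact, and in both cases
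\begin{equation}\label{eq:Fbeta}
F\leq\beta\qquad\text{on }\cN .
\end{equation}
Unless stated otherwise, constants now depend only on $n$, $\cC$ and $\eta$, and $\e$ is small in terms of these.

\section{Pinched flows and weighted estimates}\label{sec:pinched}

We will prove Theorem \ref{thm:B} by a continuity argument, whose a priori assumption is the following.

\begin{dfn}
A \textbf{pinched $\e$-flow} consists of an $\e$-flow on $[0,T]$ with $T\leq\e$, and two constants $0<z\leq\e/T$ and $|k|\leq|\kappa|z$. We require that the quantities
\[
S\equiv\Rm-kI,\qquad\rho\equiv\ell(S,z),\qquad P\equiv(S,z)/\rho
\]
satisfy $\rho>0$ and $P\in\cN$ on $B_2\times[0,T]$.
\end{dfn}

Thus $\rho$ measures the size of the curvature and $P$ its direction. We abbreviate $F=F(P)$ and $\beta=\beta(P)$. On $B_2\times(0,T]$ we have
\begin{equation}\label{eq:size}
|\Rm|+z\leq C\rho,\qquad\rho\leq C\e/t,\qquad|\Box\rho|=2|\Ric|^2\leq C\rho^2 .
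\end{equation}
In particular \eqref{eq:harnack} applies to $\rho$.

\begin{lem}\label{lem:ineq}
There are a constant $K>0$ and a smooth function $\tilde\rho$ with $\rho\leq\tilde\rho\leq C\rho$ such that, on $B_2\times[0,T]$, the operator $\cH\equiv\Box+K\rho$ satisfies
\[
\cH\tilde\rho\geq\rho^2+\rho|\nabla P|^2,\qquad\cH(\rho F)\leq C\beta\rho^2 .
\]
\end{lem}

\begin{proof}
By \eqref{eq:evol}, $(\nabla_t-\Delta)(\rho P)=(Q(\Rm),0)$. Hence, for any smooth invariant function $f$ on $\cR\times\R$,
\begin{equation}\label{eq:chain}
\Box\big(\rho f(P)\big)=f(P)\,\Box\rho+\rho^2\,Df(P)[q]-\rho\,D^2f(P)[\nabla P,\nabla P],
\end{equation}
where
\[
q=\big(Q(\Rm/\rho),0\big)-\sigma\scal\big(Q(\Rm/\rho)\big)\,P .
\]
Since $|k|/\rho\leq Cz/\rho\leq C\beta$, replacing $\Rm/\rho$ by $S/\rho$ changes $q$ by at most $C\beta$. After this replacement $q$ is a polynomial in $P$, which vanishes on $\cS$ by Lemma \ref{lem:surface}(b). Therefore $|q|\leq C\beta$.

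The second inequality follows by taking $f=F$ and using convexity, \eqref{eq:Fbeta} and \eqref{eq:size}. For the first, take $f(P)=1+\max_{\cN}|\cdot|^2-|P|^2$ and $\tilde\rho=\rho f(P)$. Then $\Box\tilde\rho\geq2\rho|\nabla P|^2-C\rho^2$, and we choose $K$ large.
\end{proof}

We will integrate these inequalities against a solution of the adjoint equation. Given $t_0\in(0,T]$, let $u>0$ be the bounded solution of
\begin{equation}\label{eq:adjoint}
\p_tu+\p_i\p_j(g^{ij}u)=K\rho u\quad\text{on }\R^n\times[0,t_0],\qquad u(\cdot,t_0)=1 .
\end{equation}
Here $\rho$ is defined on all of $\R^n$, though it need not be positive outside $B_2$. The coefficients have bounded derivatives, and hence so does $\log u$. We have no uniform lower bound for $u$, but we do have a gradient bound.

\begin{lem}\label{lem:grad}
We have $|\p\log u|\leq t^{-1/2}$ on $\R^n\times(0,t_0]$.
\end{lem}

\begin{proof}
The function $v=\log u$ solves $\p_tv+g^{ij}(v_{ij}+v_iv_j)+b^iv_i+c=0$, where $b^i=2\p_jg^{ij}$ and $c=\p_i\p_jg^{ij}-K\rho$. Note that $|\p b|\leq C\e t^{-1}$ and $|\p c|\leq C\e t^{-3/2}$. For $G=|\p v|^2$ we obtain
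\begin{align*}
-\p_tG-g^{ij}G_{ij}-(2g^{ij}v_j+b^i)G_i
&=-2g^{ij}v_{il}v_{jl}+2v_l\big(\p_lg^{ij}(v_{ij}+v_iv_j)+v_i\p_lb^i+\p_lc\big)\\
&\leq C\e\big(t^{-1/2}G^{3/2}+t^{-1}G+t^{-3/2}G^{1/2}\big).
\end{align*}
We go backwards in time from $G(\cdot,t_0)=0$. As long as $tG\leq1$, the right-hand side is at most $C\e t^{-2}$, and the maximum principle gives $tG\leq C\e$. So the bound $tG\leq1$ persists.
\end{proof}

For smooth $f$ and a cutoff function $\zeta$, integration by parts gives
\begin{equation}\label{eq:parts}
\frac d{dt}\int f\zeta u=\int(\cH f)\,\zeta u+\int fu\,\big(\p_t\zeta+g^{ij}\zeta_{ij}+X^i\zeta_i\big),
\end{equation}
where $X^i=2\p_j(g^{ij}u)/u$. By Lemma \ref{lem:grad}, $|X|\leq Ct^{-1/2}$.

\begin{lem}\label{lem:mass}
There is $A\geq2$ such that, if $B(y,Ar)\subset B_2$ and $0\leq\tau\leq s\leq\min\{t_0,r^2\}$, then
\[
\int_{B(y,r)}(\rho u)(\cdot,\tau)+\int_0^s\!\!\int_{B(y,r)}\big(\rho^2+\rho|\nabla P|^2\big)u\leq C\int_{B(y,Ar)}(\rho u)(\cdot,s).
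\]
\end{lem}

\begin{proof}
Let $Z$ be smooth and non-increasing, equal to $1$ on $(-\infty,1]$, positive exactly on $(-\infty,2)$, zero on $[2,\infty)$ and convex near $2$. Then $Z''\geq-CZ$. Put
\[
\zeta(x,t)=Z\Big(\frac{|x-y|-C_1\sqrt t}{r}\Big),\qquad A=3+C_1 .
\]
We have $\p_t\zeta=C_1|Z'|/(2r\sqrt t)$. For $t\leq r^2$, the other terms containing $Z'$ in the last bracket of \eqref{eq:parts} are bounded by $C|Z'|/(r\sqrt t)$. So for $C_1$ large that bracket is at least $-C\zeta/r^2$. Now take $f=\tilde\rho$ and apply Lemma \ref{lem:ineq} and Gr\"onwall's inequality.
\end{proof}

We end the section by describing the blow-ups of pinched flows.

\begin{lem}\label{lem:blowup}
Fix $L\geq1$. Consider pinched $\e_j$-flows with $\e_j\to0$, points $x_j\in B_{3/2}$ and times $0<t_j\leq T_j/L$. Rescale so that $(x_j,t_j)$ becomes $(0,1)$, and divide $(S,z)$ by positive constants in such a way that $\rho(0,L)$ stays bounded.

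Then, along a subsequence, the metrics converge to a constant metric on $\R^n\times(0,L)$. The pairs $(S,z)$ converge there locally uniformly, with their first spatial derivatives, to a solution of the heat equation of that metric. In the limit $z$ is constant, $dS=0$ and $|(S,z)|\leq C\rho$.
\end{lem}

\begin{proof}
Since $t_j\leq\e_j$, the rescaled balls $B_2$ exhaust $\R^n$. On compact subsets of $\R^n\times(0,L)$, the derivatives $\p g$, $\p^2g$ and $\p_tg$ tend to zero. By \eqref{eq:harnack}, $\rho$ is locally bounded there, and hence so is $(S,z)$. In coordinates, \eqref{eq:evol} gives
\[
|\Box S|\leq C\e_j\big(t^{-1/2}|\p S|+t^{-1}|(S,z)|\big),
\]
and this inequality is unchanged by the normalisation. Interior $L^p$ estimates now give the convergence and the limit equation. The Bianchi identity $d^\nabla S=0$ passes to the limit because the Christoffel symbols tend to zero.
\end{proof}

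\section{Compensation away from the surface tensors}\label{sec:comp}

The main result of this section says that $F$ remains small on average.

\begin{prop}\label{prop:avg}
Let $A'=A(A+3)$. For each $\delta>0$ there is $\e>0$ with the following property. Suppose that a pinched $\e$-flow has $F=0$ on $B_2\times\{0\}$. If $x_0\in B_1$, $A'r\leq\frac12$ and $0<t_0\leq\min\{r^2,T\}$, then
\[
\int_{B(x_0,r)}(\rho F)(\cdot,t_0)\leq\Big(\delta+C\frac{\sqrt{t_0}}r\Big)\int_{B(x_0,A'r)}\rho(\cdot,t_0),
\]
where $C$ does not depend on $\delta$.
\end{prop}

The proof rests on a dichotomy. Away from $\cS$, either $\rho$ decays no faster than a one-dimensional heat kernel, or the direction $P$ varies by a definite amount. We write
\[
D(y,\tau)\equiv B(y,\sqrt\tau)\times[\tau/4,\tau/2].
\]

\begin{lem}\label{lem:dich}
There is a constant $C_*$ with the following property. For all $\beta_0>0$ and $L\geq4$ there are $\e,c_0>0$ such that, for every pinched $\e$-flow and every $(y,\tau)\in B_{3/2}\times(0,T/L]$ with $\beta(y,\tau)\geq\beta_0$, one of the following holds:
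\begin{enumerate}
\item $\rho(y,\tau)\leq C_*\sqrt L\,\rho(y,L\tau)$;
\item $\iint_{D(y,\tau)}\rho|\nabla P|^2\geq c_0\,\tau^{n/2}\rho(y,\tau)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $C_H$ be the constant in \eqref{eq:harnack} for $N=2$, and put $C_*=2C_H$. Suppose that both alternatives fail along a sequence with $\e,c_0\to0$. Blow up at $(y,\tau)$ and normalise by $\rho(0,1)=1$. Since (a) fails, $\rho(0,L)\leq1/(C_*\sqrt L)$, so Lemma \ref{lem:blowup} applies. In the limit $\rho(0,1)=1$, hence $\rho>0$, and by \eqref{eq:harnack}
\begin{equation}\label{eq:toofast}
\rho(0,L/2)\leq\tfrac12L^{-1/2}.
\end{equation}

Since (b) fails, the limit direction equals a constant $P_0=(S_0,z_0)$ on $D(0,1)$. Each component of $(S,z)-\rho P_0$ solves the heat equation and is bounded by $C\rho$. By analyticity in space it vanishes on $\R^n\times[\frac14,\frac12]$, and by Widder's theorem it vanishes for $\frac14\leq t<L$. In particular $\beta(P_0)\geq\beta_0$. Since $z$ is constant and $dS=0$, we get
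\[
z_0\,d\rho=0\quad\text{and}\quad d\rho\wedge S_0=0\qquad\text{on }\R^n\times[\tfrac14,L).
\]
If the values of $d\rho$ spanned a space of dimension at least two, then $z_0=0$ and $S_0$ would be a surface tensor by Lemma \ref{lem:surface}(a). As $\ell(P_0)=1$, this would give $P_0\in\cS$, which is impossible.

So for $t\geq\frac14$ the function $\rho$ is a positive solution of the heat equation in one space variable. By the heat kernel representation, $(t-\frac14)^{1/2}\rho(0,t)$ is non-decreasing. Hence $\rho(0,L/2)\geq L^{-1/2}$, contrary to \eqref{eq:toofast}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:avg}]
Let $u$ solve \eqref{eq:adjoint}. Put $B^*=B(x_0,(A+3)r)$ and $\m=\int_{B(x_0,A'r)}\rho(\cdot,t_0)$. By Lemma \ref{lem:mass},
\begin{equation}\label{eq:budget}
\sup_{t\leq t_0}\int_{B^*}\rho u+\int_0^{t_0}\!\!\int_{B^*}\big(\rho^2+\rho|\nabla P|^2\big)u\leq C\m .
\end{equation}
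Apply \eqref{eq:parts} with $f=\rho F$ and a time-independent cutoff $\zeta$ that equals $1$ on $B(x_0,r)$ and is supported in $B(x_0,2r)$. The last bracket in \eqref{eq:parts} is bounded by $C/(r\sqrt t)$. Since $F=0$ initially, Lemma \ref{lem:ineq} and \eqref{eq:budget} give
\[
\int_{B(x_0,r)}(\rho F)(\cdot,t_0)\leq CJ+C\frac{\sqrt{t_0}}r\,\m,\qquad J\equiv\int_0^{t_0}\!\!\int_{B(x_0,2r)}\beta\rho^2u\,dy\,d\tau .
\]
To estimate $J$, fix $\beta_0$ and $L$ and split its domain into three parts. Recall that $\beta\leq C$. The constants $C$ below do not depend on $\beta_0$ or $L$.

\textbf{Step 1: points with $\beta<\beta_0$ or $\tau>t_0/(2L)$.} By \eqref{eq:budget} and the bound $\rho\leq C\e/\tau$, these contribute at most $C(\beta_0+\e\log(2L))\m$. At all other points Lemma \ref{lem:dich} applies.

\textbf{Step 2: points where (a) holds.} Fix $\tau$ and put $s=2L\tau\leq t_0$. Cover $B(x_0,2r)$ by balls $B_i$ of radius $\sqrt s$, centred in it, whose dilates $AB_i\subset B^*$ have bounded overlap. By \eqref{eq:harnack} and Lemma \ref{lem:mass},
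\[
\sup_{B_i}\rho(\cdot,s/2)\leq C\inf_{AB_i}\rho(\cdot,s),\qquad\int_{B_i}(\rho u)(\cdot,\tau)\leq C\int_{AB_i}(\rho u)(\cdot,s).
\]
So the contribution at time $\tau$ is at most
\[
C\sqrt L\sum_i\int_{B_i}\rho(\cdot,s/2)\,(\rho u)(\cdot,\tau)\leq C\sqrt L\int_{B^*}(\rho^2u)(\cdot,s).
\]
Integrating with $d\tau=ds/(2L)$ and using \eqref{eq:budget}, we obtain at most $CL^{-1/2}\m$.

\textbf{Step 3: points where (b) holds.} Since $\tau\leq t_0/2$, the Harnack inequality for the backward equation \eqref{eq:adjoint} gives $u(y,\tau)\leq C\inf_{D(y,\tau)}u$. Hence
\[
(\rho^2u)(y,\tau)\leq\frac{C\e}{c_0}\,\tau^{-1-n/2}\iint_{D(y,\tau)}\rho|\nabla P|^2u .
\]
A point $(x,t)$ lies in $D(y,\tau)$ only if $2t\leq\tau\leq4t$ and $|x-y|<\sqrt\tau$. By Fubini's theorem and \eqref{eq:budget}, these points contribute at most $C\e\m/c_0$.

Altogether,
\[
J\leq C\big(\beta_0+L^{-1/2}+\e\log(2L)+\e/c_0\big)\m .
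\]
We choose $\beta_0$ small and $L$ large, which fixes $c_0$, and then choose $\e$ small.
\end{proof}

\section{Almost preservation and closedness}\label{sec:final}

The continuity argument requires a pointwise improvement of the pinching.

\begin{prop}\label{prop:point}
For each $z_*>0$ there is $\e>0$ such that every pinched $\e$-flow with $z\geq z_*$ and $F=0$ on $B_2\times\{0\}$ satisfies $F(0,T)<\eta$.
\end{prop}

Proposition \ref{prop:avg} says nothing at points where $\rho$ is much smaller than its nearby values. We avoid this difficulty by maximising $F+t\rho$ instead of $F$. To localise, we use a barrier on a shrinking domain, in the spirit of \cite{Bam}.

\begin{proof}
Suppose that $F(0,T)\geq\eta$ along a sequence of such flows with $\e\to0$. We omit the index.

\textbf{Step 1: choice of a point.} Let
\[
\varphi=\frac{|x|^2-1+t^{1/4}}{\sqrt t},\qquad b=\frac{e^\varphi}t,\qquad\Omega=\{(x,t):0<t\leq T,\ \varphi\leq0\}.
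\]
On $\Omega$ we have $\p_t\varphi\geq\frac14t^{-5/4}$ and $|\p\varphi|^2+|\p^2\varphi|\leq C/t$. Hence $\Box b\geq0$ on $\Omega$ once $T$ is small. Consider
\[
V=F+t\rho-b/\rho .
\]
Where $\varphi=0$ we have $b/\rho\geq1/(C\e)$, so $V<0$. For each fixed flow, $V\leq F+t\rho\to0$ uniformly as $t\to0$. Also $b(0,T)\to0$ along the sequence, while $\rho\geq z_*/C$. So eventually $V$ has a maximum $m\in[\eta/2,C]$ on $\Omega$, attained at some point $(x_*,t_*)$.

At this point $b\leq(F+t\rho)\rho\leq C\e/t$, so $\varphi(x_*,t_*)\to-\infty$. It follows that, for each fixed $N$, the cylinder $B(x_*,N\sqrt{t_*})\times(0,t_*]$ eventually lies in $\Omega$.

Now put
\[
H=(m-F)\rho+b=(m-V)\rho+t\rho^2 .
\]
Then $H\geq t\rho^2$ on $\Omega$, with equality at $(x_*,t_*)$. By \eqref{eq:size} and Lemma \ref{lem:ineq}, there is a constant $\Lambda>0$ with $\Box H\geq-\Lambda\rho^2\geq-\Lambda H/t$.

Let $\rho_*=\rho(x_*,t_*)$ and $w=t_*\rho_*\leq C\e$. Set $\hat\rho=\rho/\rho_*$ and $\hat H=H/(t_*\rho_*^2)$, and pass to the rescaled coordinates in which $(x_*,t_*)$ becomes $(0,1)$. Then
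\begin{equation}\label{eq:hat}
\hat\rho(0,1)=\hat H(0,1)=1,\qquad\Box(t^\Lambda\hat H)\geq0,\qquad\hat H\geq t\hat\rho^2,\qquad w\hat H\geq(m-F)\hat\rho .
\end{equation}
By Lemma \ref{lem:blowup}, along a subsequence $\hat\rho$ converges to a solution $\rho_\infty\geq0$ of the heat equation on $\R^n\times(0,1)$.

\textbf{Step 2: the limit is positive.} Let $\gamma,N>0$ and let $M$ be the maximum of $\hat\rho(\cdot,\frac12)$ on $\overline B_N$. We claim that
\[
t^{-1}\hat\rho\leq2M+2^{\Lambda+1}\gamma\,t^\Lambda\hat H+\frac{|x|^2+4nt}{\gamma N^2}\qquad\text{on }B_N\times[\tfrac12,1].
\]
The left-hand side is a subsolution of $\Box$ by \eqref{eq:size}, and the right-hand side is a supersolution. The inequality is clear at $t=\frac12$. On $|x|=N$ it follows from $2\hat\rho\leq\gamma\hat\rho^2+\gamma^{-1}$ and $\hat\rho^2\leq2\hat H$. So the claim holds by the maximum principle.

At $(0,1)$ the claim reads $1\leq2M+2^{\Lambda+1}\gamma+4n/(\gamma N^2)$. Fixing $\gamma$ small and then $N$ large, we obtain $M\geq\frac14$. Hence $\rho_\infty$ is not identically zero, and so it is positive. In particular, the directions $P$ converge locally uniformly to a limit $P_\infty$.

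\textbf{Step 3: the contradiction.} By \eqref{eq:hat} and the weak Harnack inequality, $\hat H$ is bounded in $L^p$, for some $p>0$, on each compact subset of $\R^n\times(0,1)$. Since $w\to0$ and $m\geq\eta/2$, the last inequality in \eqref{eq:hat} gives $F(P_\infty)\geq\eta/2$ everywhere.

Fix $r>0$ and $0<t<\min\{r^2,1\}$. Apply Proposition \ref{prop:avg} with centre $x_*$, radius $r\sqrt{t_*}$ and time $tt_*$. As $\e\to0$ we may let $\delta\to0$, and we find
\[
\frac\eta2\int_{B_r}\rho_\infty(\cdot,t)\leq C\frac{\sqrt t}r\int_{B_{A'r}}\rho_\infty(\cdot,t).
\]
By Widder's theorem, $\rho_\infty(\cdot,t)\,dx$ converges as $t\to0$ to a non-zero Radon measure $\mu$. The last inequality forces $\mu(B_r)=0$ for every $r$, a contradiction.
\end{proof}

We can now prove the two theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{thm:B}]
Suppose first that $\cC$ is unbounded. On $B_r\times[0,T]$ put
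\[
S=\Rm-\kappa I,\qquad z(x)=\Big(\frac r{r-|x|}\Big)^2,\qquad\widetilde P=\frac{(S,z(x))}{\ell(S,z(x))}.
\]
We claim that, for $\e$ small in terms of $\cC$, $\eta$ and $r$, we have $\ell(S,z(x))>0$ and $F(\widetilde P)<\eta$ everywhere.

This holds at $t=0$, where $\widetilde P\in\cK$. It holds near $\p B_r$ for all $t$, because $S$ is bounded and so $\widetilde P\to o$. As long as it holds, $\ell(S,z(x))\geq z(x)/C$. Hence, if the claim fails, there is a first time $t_1>0$ and a point $x_1$ with $F(\widetilde P(x_1,t_1))=\eta$. Let $z_1=z(x_1)$. At this point $|\widetilde P-o|\geq\eta$, so $|S|\geq z_1/C$. Since $|S|\leq C\e/t_1$, we get $t_1z_1\leq C\e$.

Let $\lambda=\gamma(r-|x_1|)$, where $\gamma$ is a small constant. On $B(x_1,2\lambda)\times[0,t_1]$ we have $|z(x)/z_1-1|\leq C\gamma$. So, for $\gamma$ small, replacing $z(x)$ by the constant $z_1$ keeps $\ell$ positive and moves $\widetilde P$ by at most $\eta$. The new direction lies in $\cN$ and has $F=0$ at $t=0$. Now rescale by $\lambda$ about $x_1$, and set
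\[
z=\lambda^2z_1=\gamma^2r^2,\qquad k=\lambda^2\kappa,\qquad T'=t_1/\lambda^2 .
\]
Then $|k|\leq|\kappa|z$ and $zT'\leq C\e$. We have obtained a pinched $C'\e$-flow on $[0,T']$, where $C'$ also depends on $r$, with $F(0,T')=\eta$. This contradicts Proposition \ref{prop:point} with $z_*=\gamma^2r^2$, and proves the claim.

Since $z(0)=1$, the claim gives $\dist\big((S,1)/\ell(S,1),\cK\big)\leq4\eta$ at $x=0$. Consider the function $(S,z)\mapsto\dist(S,z\cC_0)$ on $\cR\times[0,\infty)$, where $0\cdot\cC_0$ denotes the recession cone. It is continuous and $1$-homogeneous, and it vanishes on the compact set $\cK$. Therefore $\dist(\Rm,\cC)\leq\omega(\eta)\,\ell(S,1)$ at $x=0$, where $\omega(\eta)\to0$ as $\eta\to0$. As $\ell$ does not depend on $\eta$, a small choice of $\eta$ gives the theorem.

If $\cC$ is bounded, we apply this to the two line-free conditions $\cC_\pm=\cC\pm[0,\infty)I$, whose intersection is $\cC$. For small $\delta'$, the tensors $R$ lying within $\delta'(1+|R|)$ of both $\cC_+$ and $\cC_-$ form a compact set. These sets decrease to $\cC$ as $\delta'\to0$, and the conclusion follows.
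\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Fix a point of the manifold, and choose coordinates centred there with $g=g_{\rm eucl}$ at the origin. Cut off $g-g_{\rm eucl}$ and $g_j-g_{\rm eucl}$ by a fixed function of small support. We may then assume that Theorem \ref{thm:KL} applies to $g$ and to all $g_j$, that $g_j\to g$ uniformly on $\R^n$, and that $\Rm(g_j)\in\cC$ on a fixed ball $B_r$. Let $g(t)$ and $g_j(t)$ be the corresponding flows.

Interpolating between uniform convergence and the derivative bounds of Theorem \ref{thm:KL}, we get
\begin{equation}\label{eq:conv}
\sup_{\R^n\times(0,1]}t^{i/2}\big|\p^i\big(g_j(t)-g(t)\big)\big|\to0\qquad\text{for every }i .
\end{equation}
Given $\delta>0$, take $\e$ from Theorem \ref{thm:B}. The derivatives of $g(t)$ are bounded. So there is $T\in(0,\e]$ such that $g_j(t)$ is an $\e$-flow on $[0,T]$ for all large $j$. Hence, at the origin,
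\[
\dist\big(\Rm(g_j(t)),\cC\big)\leq\delta\big(1+|\Rm(g_j(t))|\big)\qquad\text{for }0<t\leq T .
\]
We let $j\to\infty$, using \eqref{eq:conv}, then $t\to0$, and finally $\delta\to0$. This gives $\Rm(g)\in\cC$ at the chosen point.
\end{proof}

\begin{rem}\label{rem:Loh}
Lohkamp's results on negative \emph{Ricci} curvature are often summarised by saying that such metrics are $C^0$-dense for $n\geq3$. If this is read as uniform convergence of metric tensors, it is incompatible in dimension three with Corollary \ref{cor:list}(f). Approximation in weaker senses, such as the Gromov--Hausdorff sense, is not affected, and neither is the scalar curvature theorem quoted in the introduction.

The difference between Ricci and scalar curvature is easy to see under $C^\alpha$ convergence. There $|\Rm|\leq Ct^{\alpha/2-1}$ is integrable in time, so on a closed manifold \eqref{eq:chain} and the maximum principle already keep $P$ near $\cK$. The argument needs $|\Rm|\leq C\rho$. In dimension three this follows from an upper Ricci bound, but it does not follow from an upper scalar bound.
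\end{rem}

\end{document}
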